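\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{sampling}[theorem]{Sampling}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}

\title[Airy edge behind Fr\'echet outliers]{Airy edge behind Fr\'echet outliers for Wigner and sparse Wigner matrices, in and beyond the crossover regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

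\begin{document}

\begin{abstract}
Take a symmetric random matrix with about $n^\mu$ nonzero entries per row, $0<\mu\le1$, whose entries have tail $cx^{-\alpha}$. At the crossover exponent $\alpha=2+2/\mu$ the largest eigenvalue is known to follow a deformed Fr\'echet law, which has an atom at $2$. We resolve this atom. Behind a Poisson number of outliers, the spectrum has the edge statistics of a matrix with bounded entries. For Wigner matrices this gives $\P(n^{2/3}(\lambda_1-2)\le s)\to e^{-c/2}F_1(s)$, where $F_1$ is the Tracy--Widom distribution function. The outlier eigenvectors are localized, and all others are completely delocalized. Under a bound on the density of the tail, we show that the Airy edge persists for all $\alpha>2+4/(3\mu)$, where there are polynomially many outliers. In particular, if $\alpha>10/3$ and $K$ entries on and above the diagonal of a Wigner matrix exceed $\sqrt n$ in modulus, then its $(K+1)$-st eigenvalue has Tracy--Widom fluctuations and is separated from the $K$-th. We also prove that this description fails for $\alpha\le10/3$.
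\end{abstract}

\maketitle

\section{Introduction}

Let $A_n=n^{-1/2}(a_{ij})$ be a real symmetric $n\times n$ matrix whose entries on and above the diagonal are i.i.d., centered and of unit variance. Its spectrum fills the semicircle on $[-2,2]$, whatever the tail of the entries. In the Gaussian case the rescaled top eigenvalues $n^{2/3}(\lambda_j-2)$ converge to the Airy$_1$ point process $\chi_1>\chi_2>\cdots$, and $\chi_1$ has the Tracy--Widom distribution $F_1$ \cite{TW}.

The top of the spectrum does depend on the tail. Lee and Yin \cite{LY} proved that $\lambda_1$ has Tracy--Widom fluctuations if and only if $x^4\P(|a_{11}|>x)\to0$. For tails of index $\alpha<4$, the largest eigenvalues follow the largest entries and have Poisson statistics \cite{Sos,ABP}; see \cite{BP,AT} for band and sparse matrices. The borderline case $x^4\P(|a_{11}|>x)\to c$ was discussed in \cite{BBP} and settled for symmetric laws by Diaconu \cite{Dia}. There $\lambda_1$ converges in law to $f(\xi)$, where $\P(\xi\le x)=\exp(-cx^{-4}/2)$ and
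\[
f(x)=x+x^{-1}\quad(x\ge1),\qquad f(x)=2\quad(0\le x\le1).
\]
Han \cite{Han} extended this deformed Fr\'echet law to several eigenvalues and to sparse, band and sample covariance matrices, and studied the outlier eigenvectors. Crossover laws of a similar shape were recently found for sample correlation matrices \cite{LPZZ,LLLXZ}.

The results of \cite{Dia,Han} see the spectrum on the scale $1$, on which all but finitely many edge eigenvalues collapse to the point $2$. They leave open whether heavy tails destroy the Airy edge or only place outliers in front of it. We show that the edge survives, and strengthen the main theorem of \cite{Han} in four ways: (1) we find the fluctuations of the eigenvalues that converge to $2$, for every polynomial sparsity and without symmetry of the law; (2) we allow heavier tails, with up to $n^{1/3-o(1)}$ outliers; (3) at the crossover we decide for every eigenvector whether it is localized or delocalized; and (4) for Wigner matrices we identify the exponent at which our description breaks down.

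To our knowledge, Airy statistics at $2$ had not been established for any Wigner matrix that violates the Lee--Yin condition. The closest results under such weak moment assumptions concern the bulk \cite{Agg} and the lower edge of sample covariance matrices \cite{BLX}, where large entries create no outliers.

\subsection{Wigner matrices and sparse Wigner matrices}

\begin{definition}\label{def}
Let $\mu\in(0,1]$ and $p_n=n^\mu$. Let $a$ be a real random variable with
\[
\E a=0,\qquad \E a^2=1,\qquad \lim_{x\to\infty}x^\alpha\P(|a|>x)=c\in(0,\infty).
\]
The symmetric matrix $\Xi=\Xi_n$ has entries $\Xi_{ij}=p_n^{-1/2}b_{ij}a_{ij}$. Here all variables with $i\le j$ are independent, $a_{ij}$ is a copy of $a$, and $b_{ij}$ is Bernoulli with mean $p_n/n$. Its eigenvalues are $\lambda_1\ge\dots\ge\lambda_n$, with unit eigenvectors $v_1,\dots,v_n$, and $\lambda_0:=\infty$. Let $\zeta_1\ge\zeta_2\ge\cdots$ be the numbers $|\Xi_{ij}|$, $i\le j$, in decreasing order, and put
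\[
K=\#\{k:\zeta_k>1\},\qquad \gamma=1+\mu-\tfrac12\alpha\mu .
\]
\end{definition}

One has $\E K\sim\frac c2n^\gamma$, and the crossover regime of \cite{Dia,Han} is $\gamma=0$. Fix a finitely supported variable $\tilde a$ with the same moments as $a$ of all integer orders less than $\alpha$. It exists by Carath\'eodory's theorem. The \emph{reference matrix} $\tilde\Xi$ is defined like $\Xi$ with $\tilde a$ in place of $a$, and has eigenvalues $\tilde\lambda_1\ge\dots\ge\tilde\lambda_n$. Let $\mathcal F_n$ be the $\sigma$-field generated by the positions and values of the entries of $\Xi$ of modulus larger than $1$. We write ``whp'' for ``with probability tending to one''.

\begin{theorem}\label{main}
Assume $0\le\gamma<1/3$, that is,
\[
2+\frac4{3\mu}<\alpha\le2+\frac2\mu .
\]
If $\gamma>0$, assume also that on some half-line $[x_0,\infty)$ the variable $|a|$ has a density bounded by $Cx^{-\alpha-1}$. Fix $\delta>0$. Then there is a random index $J\ge0$, defined on an extension of the probability space, with the following properties.
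\begin{enumerate}
\item (Outliers) In probability, $\max_{k\le\sqrt n}|\lambda_k/f(\zeta_k)-1|\to0$ and $(J-K)/n^\gamma\to0$. If $\gamma<\mu/2$, then $J=K$ whp.
\item (Gap) Whp, $\lambda_J-\lambda_{J+1}\ge n^{-2\gamma-\delta}$.
\item (Edge universality) For fixed $k$, uniformly in $E\in\R$ and in $1$-Lipschitz functions $F:\R^k\to[-1,1]$,
\[
\E\Big[F\big((n^{2/3}(\lambda_{J+j}-E))_{j\le k}\big)\,\Big|\,\mathcal F_n\Big]-\E F\big((n^{2/3}(\tilde\lambda_j-E))_{j\le k}\big)\longrightarrow0\quad\text{in }L^1 .
\]
In particular, the following limits hold in law, jointly in $j$.
\begin{enumerate}
\item For every $\mu$, $n^{2/3}(\lambda_{J+j}-\lambda_{J+j+1})\to\chi_j-\chi_{j+1}$.
\item For $\mu>1/3$, $n^{2/3}(\lambda_{J+j}-L_n)\to\chi_j$. Here $L_n=2$ if $\mu>2/3$, and $L_n=2+\E a^4/p_n$ otherwise.
\item For $\mu<1/3$, $\sqrt{np_n}\,(\lambda_{J+1}-\E\tilde\lambda_1)\to\mathcal N(0,2\E a^4)$.
\end{enumerate}
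\item (Edge eigenvectors) For fixed $j\ge1$ there is a random unit vector $u$ such that $\|u\|_\infty\le n^{-1/2+\delta}$ whp and $\|v_{J+j}-u\|_2\to0$ in probability.
\end{enumerate}
\end{theorem}

The fourth moment of $a$ is finite when $\mu\le2/3$, since then $\alpha>4$. The condition $\gamma<\mu/2$ is automatic at the crossover and whenever $\mu\ge2/3$. So for Wigner matrices with $10/3<\alpha\le4$ we obtain
\[
n^{2/3}(\lambda_{K+j}-2)\xrightarrow{\ \text{law}\ }\chi_j,\qquad j=1,2,\dots
\]
This covers, for instance, normalized Student entries with between $10/3$ and $4$ degrees of freedom, for which $\lambda_1$ tends to infinity.

At the crossover no regularity of the law is needed, and more can be said. Let $\mathbf e_i$ be the coordinate vectors. If $\zeta_k=|\Xi_{ij}|$ with $i<j$, put $\mathbf x_k=(\mathbf e_i+\operatorname{sgn}(\Xi_{ij})\mathbf e_j)/\sqrt2$.

\begin{theorem}\label{cross}
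Let $\alpha=2+2/\mu$. Then $K$ converges in law to a Poisson variable of mean $c/2$, and the following hold.
\begin{enumerate}
\item (Inside the atom) If $\mu>1/3$, then for all $k\ge1$ and $s\in\R$,
\[
\P\big(n^{2/3}(\lambda_k-L_n)\le s\big)\longrightarrow\sum_{l=0}^{k-1}e^{-c/2}\frac{(c/2)^l}{l!}\,\P(\chi_{k-l}\le s).
\]
For $k=1$ the limit is $e^{-c/2}F_1(s)$.
\item (Localization) $\max_{k\le K}\big|\langle v_k,\mathbf x_k\rangle^2-(1-\zeta_k^{-2})\big|\to0$ in probability.
\item (Complete delocalization) For every $\delta>0$, whp $\|v_k\|_\infty\le n^{-1/2+\delta}$ for all $K<k\le n-K$.
\end{enumerate}
\end{theorem}

\begin{remark}
Applying (2) to $-\Xi$ as well, we see that exactly $2K$ eigenvectors are localized. The mobility edge described in \cite{Han} is therefore sharp at the level of single eigenvectors. For Wigner matrices, delocalization away from $\pm2$ is due to Aggarwal \cite{Agg}.

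Part (2) is essentially \cite[Theorem 1.2(3)]{Han}. That statement omits the square on the overlap and conditions on $\lambda_k>2$. The conditioning has to be $k\le K$: for $\mu=1$ the event $\{\lambda_1>2,\ K=0\}$ has limiting probability $e^{-c/2}(1-F_1(0))>0$, and on it $v_1$ is delocalized whp.
\end{remark}

\subsection{The exponent $10/3$}
The bound $\gamma<1/3$ has a simple heuristic explanation. Since $f(1+s)\approx2+s^2$, an entry interferes with the Airy window when its modulus is within $n^{-1/3}$ of $1$. There are about $n^{\gamma-1/3}$ such entries. For Wigner matrices we prove that this obstruction is real.

\begin{theorem}\label{sharp}
Let $\mu=1$ and $2<\alpha\le10/3$. Suppose that $a$ has a bounded density $\varrho$ with $\liminf_{x\to+\infty}x^{\alpha+1}\varrho(x)>0$. Then the two statements
\[
n^{2/3}(\lambda_K-\lambda_{K+1})\to\infty\ \text{ in probability},\qquad n^{2/3}(\lambda_{K+1}-\lambda_{K+4})\to\chi_1-\chi_4\ \text{ in law}
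\]
cannot both hold.
\end{theorem}

This theorem concerns the splitting of the spectrum at the index $K$. We do not identify the local statistics near $2$ when $\gamma\ge1/3$, and we do not treat the band and covariance models of \cite{Han}.

\subsection{Plan of the paper}
Section \ref{s2} proves Theorems \ref{main} and \ref{cross}. As in \cite{Agg,Han}, we resample the large entries separately. The matrix of small entries is compared with $\tilde\Xi$ through regularized eigenvalues, an idea of Knowles and Yin \cite{KY1} and of Landon, Lopatto and Marcinek \cite{LLM}. We then show that the large entries shift the labels of the edge eigenvalues without moving them. For perturbations of bounded rank this is the eigenvalue sticking of \cite{KY2}. Here the rank is almost $n^{1/3}$ and the spikes accumulate at the critical value. We handle this by measuring each spike against its own threshold, and by averaging over its position and its value. Section \ref{s3} proves Theorem \ref{sharp}.

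\section{Proof for sparse Wigner matrices}\label{s2}

We may assume $2\gamma+\delta<2/3$. Fix a small $\eps>0$ and put
\[
t=n^{-\eps},\qquad \rho=n^{\gamma+\alpha\eps},\qquad M=\lceil\alpha\rceil\ge4,\qquad \nu=\eps/(2M).
\]
A constant $C$ appearing in an exponent depends only on $\alpha$. We take $\eps$ so small that, for each of the finitely many such constants, $C\eps$ is less than $\mu$, $\delta$, $1/3-\gamma$ and $2/3-2\gamma-\delta$, and less than $\mu/2-\gamma$ when this is positive. An event is \emph{overwhelmingly likely} if its complement has probability $O(n^{-D})$ for every $D$.

For a symmetric matrix $X$ we write $G(z)=(X-z)^{-1}$ and $m=n^{-1}\Tr G$, and $N_X(E)$ is the number of eigenvalues larger than $E$. The Stieltjes transform of the semicircle law is $\msc$. It satisfies $|\msc|\le1$, $|\msc(z)+1|\le C|z-2|^{1/2}$, and $\msc(f(\theta))=-1/\theta$ for $\theta>1$.

\subsection{Preliminary results}
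We use two inputs on matrices with all moments finite.

\begin{theorem}[{\cite[Theorems 2.8, 2.12, Remark 2.15, Lemma 4.4]{EKYY}}]\label{ll}
Let $q=n^\phi$ with $0<\phi\le1/2$. Let $X$ be symmetric, with independent centered entries of variance $1/n$ on and above the diagonal, and $\E|X_{ij}|^s\le C^s/(nq^{s-2})$ for all $s\ge3$. Fix $\eps',\Sigma>0$. It is overwhelmingly likely that, for all $z=E+\ii\eta$ with $|E|\le\Sigma$ and $1/n\le\eta\le3$,
\[
\max_{i,j}|G_{ij}-\delta_{ij}\msc|\le n^{\eps'}\Big(\frac1q+\frac1{\sqrt{n\eta}}\Big),\qquad |m-\msc|\le n^{\eps'}\Big(\frac1q+\frac1{n\eta}\Big),
\]
and that $|\lambda_1(X)-2|+|\lambda_n(X)+2|\le n^{\eps'}(q^{-2}+n^{-2/3})$.
\end{theorem}

This applies to $\tilde\Xi$ with $q=n^{\mu/2}$.

\begin{theorem}\label{ref}
(i) There is $c_1>0$ such that, for each $\eps'>0$, it is overwhelmingly likely that $\tilde\lambda_1-\tilde\lambda_l\ge c_1(l/n)^{2/3}$ for all $l\ge n^{\eps'}$.

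(ii) The limits (a), (b), (c) of Theorem \ref{main} hold with $\tilde\lambda_j$ in place of $\lambda_{J+j}$.
\end{theorem}

For $\mu=1$ these statements follow from \cite[Theorem 2.2]{EYY} and \cite[Theorem 2.7]{BEY}. For $\mu<1$ the normalized fourth cumulant $\E\tilde a^4-3p_n/n$ is bounded below, so $\tilde\Xi$ is a sparse matrix in the sense of Huang and Yau \cite{HY}. Their Theorem 1.6 and Proposition 2.4 place every $\tilde\lambda_l$ within $n^{-2/3+o(1)}$ of the $l$-th quantile of a random measure with a square-root edge, which gives (i). Their Theorem 1.7 gives (a). Statement (b) is \cite[Theorem 2.10, Remark 2.11]{LS}. It is written there for a zero diagonal, with the remark that this can be dropped; see also \cite[Theorem 1.7, Remark 2.5]{HY}. Statement (c) is \cite[Theorem 1.2, Remark 1.3]{HK}, which extends \cite{HLY}.

\subsection{Sampling procedure}
Let $h$ and $\tilde h$ denote generic entries of $\Xi$ and $\tilde\Xi$. By the definition of $\gamma$,
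\begin{equation}\label{tail}
\P(|h|>x)\le Cn^{\gamma-2}x^{-\alpha}\quad(x>0),\qquad \P(|h|>x)=(c+o(1))\,n^{\gamma-2}x^{-\alpha}
\end{equation}
where the second estimate is uniform in $x\ge t$. For $\gamma=0$ it follows that the $\zeta_k$ converge to the Poisson process of intensity $\frac12c\alpha x^{-\alpha-1}dx$, and that $K$ is asymptotically Poisson of mean $c/2$. It also follows that, for any $\beta_n\to0$,
\begin{equation}\label{near1}
\E\,\#\{k:|\zeta_k-1|\le\beta_n\}=o(n^\gamma).
\end{equation}

\begin{sampling}
Carry out three independent steps.
\begin{enumerate}
\item Let $\bar H$ be symmetric with i.i.d.\ entries, distributed as $\bar h$, the variable $h$ conditioned on $|h|\le t$. Put $\sigma^2=n\operatorname{Var}\bar h$ and $W=\sigma^{-1}(\bar H-\E\bar H)$.
\item Mark each site $i\le j$ independently with probability $\P(|h|>t)$. List the marked sites as $(i_1,j_1),\dots,(i_r,j_r)$, in random order and with random orientations.
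\item Let $y_1,y_2,\dots$ be i.i.d., distributed as $h$ conditioned on $|h|>t$.
\end{enumerate}
Overwriting the entries $(i_k,j_k)$ and $(j_k,i_k)$ of $\bar H$ by $y_k$ produces a matrix with the law of $\Xi$. We take it to be $\Xi$. Then $W$ is independent of $\mathcal F_n$.
\end{sampling}

\begin{lemma}\label{mom}
We have $|\E\bar h|\le C\rho n^{-2}$ and $|\sigma-1|\le C\rho/n$. An entry $w$ of $W$ satisfies $|w|\le2t$ and
\[
|\E w^s-\E\tilde h^s|\le C\rho n^{-2}\quad(s=1,\dots,M-1),\qquad \E|w|^M+\E|\tilde h|^M\le C\rho n^{-2}.
\]
\end{lemma}

\begin{proof}
Integrating \eqref{tail} gives $\E[|h|^s;|h|>t]\le C\rho n^{-2}$ for $0\le s<\alpha$. Moreover
\[
\E[|h|^M;|h|\le t]\le n^{\gamma-2}\,\E[|a|^\alpha;|a|\le n^{\mu/2}]\le Cn^{\gamma-2}\log n .
\]
Hence $|\E\bar h^s-\E h^s|\le C\rho n^{-2}$ for $s<M$, which includes the first two claims. Since $\E|\bar h|^s\le C/n$ for $s\ge2$, centering and rescaling change each moment by $O(\rho n^{-2})$. Finally, $\E h^s=\E\tilde h^s$ for $s<M$, and $\E|\tilde h|^M\le Cn^{\mu-1-M\mu/2}\le Cn^{\gamma-2}$.
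\end{proof}

In particular Theorem \ref{ll} applies to $W$ with $q=n^\eps$. The probability that a diagonal site is marked, or that two marked sites share an index, is $O(\rho^2/n)=o(1)$. Also $r\le C\rho$ whp. We work on the event that $r\le C\rho$ and the $2r$ indices are distinct. Given this event and $r$, the tuple $S=(i_1,j_1,\dots,i_r,j_r)$ is uniform among tuples of distinct indices, and is independent of $W$ and $(y_k)$.

Let $U$ be the $n\times2r$ matrix with columns $\mathbf e_i$, $i\in S$. Put $\theta_k=y_k-\bar H_{i_kj_k}$ and
\[
V_0=\bigoplus_{k\le r}\begin{pmatrix}0&y_k\\y_k&0\end{pmatrix},\qquad V=\bigoplus_{k\le r}\begin{pmatrix}0&\theta_k\\\theta_k&0\end{pmatrix},\qquad H=W+UVU^T .
\]
We have $\Xi=\bar H+UVU^T$ and $\E\sum_k\bar H_{i_kj_k}^2\le C\rho/n$. By Lemma \ref{mom} and Markov's inequality, whp
\begin{equation}\label{approx}
\|\Xi-H\|\le C\rho/n,\qquad \|V-V_0\|\le n^{-1/3},\qquad \|V^{-1}-V_0^{-1}\|\le2n^{2\eps-1/3}.
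\end{equation}

\subsection{Universality for the matrix of small entries}
Call a symmetric matrix \emph{regular} if its norm is at most $3$ and $|G_{ij}(z)|\le n^\nu$ for all $i,j$ and all $z$ with $\im z\ge1/n$. A unit eigenvector $u$ of a regular matrix, with eigenvalue $\lambda$, satisfies
\begin{equation}\label{deloc}
u(i)^2\le n^{-1}\im G_{ii}(\lambda+\ii/n)\le n^{\nu-1}.
\end{equation}
For a site $(i,j)$, let $\Delta$ be the matrix with ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. Let $\partial$ be the derivative in the direction $\Delta$.

\begin{lemma}\label{swap}
Let $\Phi$ be a smooth function of a symmetric matrix with $|\Phi|\le1$. Suppose that $|\partial^s\Phi(X)|\le n^{\eps-1/3}$ for all sites, all $1\le s\le M$ and all regular $X$. Then $|\E\Phi(W)-\E\Phi(\tilde\Xi)|\le n^{-\eps}$ for large $n$.
\end{lemma}

\begin{proof}
Replace the entries of $W$ by those of $\tilde\Xi$, one site at a time. Theorem \ref{ll} applies to each intermediate matrix $X$ with $q=n^\eps$. So it is overwhelmingly likely that $\|X\|\le5/2$ and that $|G_{ij}(z)|\le n^\nu/2$ whenever $\im z\ge1/n$. Since $tn^\nu\to0$, the resolvent identity then shows that $X+x\Delta$ is regular for all $|x|\le4t$.

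Let $Q$ be $X$ with the current entry set to zero. The event that $Q+x\Delta$ is regular for all $|x|\le2t$ is overwhelmingly likely and depends only on $Q$. On this event, expand $\Phi(Q+w\Delta)$ and $\Phi(Q+\tilde h\Delta)$ around $Q$, with remainders of order $M$. By Lemma \ref{mom}, their expectations differ by $O(\rho n^{-2}n^{\eps-1/3})$. Summing over at most $n^2$ sites gives $O(\rho n^{\eps-1/3})$, which is at most $n^{-\eps}$.
\end{proof}

From now on $\omega_1\ge\dots\ge\omega_n$ are the eigenvalues of $W$, and $u_1,\dots,u_n$ are its unit eigenvectors.

\begin{proposition}\label{comp}
Let $F:\R^k\to[-1,1]$ be smooth, with derivatives up to order $M$ bounded by $C_0$. Uniformly in such $F$, in $E\in\R$ and in $l_1,\dots,l_k\le n$,
\[
\E F\big((n^{2/3}(\omega_{l_j}-E))_j\big)=\E F\big((n^{2/3}(\tilde\lambda_{l_j}-E))_j\big)+O(n^{-\eps}).
\]
\end{proposition}

\begin{proof}
We use a variant of the regularization in \cite{KY1,LLM} that needs no rigidity estimate. Let $\phi(x)=(1+e^{-x})^{-1}$. Let $\Theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Define
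\[
\mathcal N(x)=\Tr\phi(n(X-x)),\qquad \Lambda_l(X)=-4+\int_{-4}^4\Theta(\mathcal N(x)-l+1)\,dx .
\]
Put $b=2n^{-1}\log n$. If $x\le\lambda_l(X)-b$, then $\mathcal N(x)\ge l-1/n$. If $x\ge\lambda_l(X)+b$, then $\mathcal N(x)\le l-1+1/n$. So $|\Lambda_l-\lambda_l(X)|\le b$ when $\|X\|\le3$, and all derivatives of the integrand vanish unless $|x-\lambda_l(X)|\le b$.

The function $\phi'(z)=(4\cosh^2(z/2))^{-1}$ is analytic for $|\im z|<\pi$ and decays exponentially. Let $\Gamma$ consist of the two lines $\im z=\pm1/n$. We have $\partial\mathcal N(x)=\Tr[\Delta\,n\phi'(n(X-x))]$. Applying Cauchy's formula and differentiating $s-1$ more times gives
\[
|\partial^s\mathcal N(x)|\le C\int_\Gamma n|\phi'(n(z-x))|\,|\Tr(\Delta G(z))^s|\,|dz|\le Cn^{s\nu}
\]
for regular $X$. Hence $|\partial^s\Lambda_l|\le Cn^{s\nu-1}\log n$. Since $M\nu=\eps/2$, Lemma \ref{swap} applies to $\Phi=F((n^{2/3}(\Lambda_{l_j}-E))_j)$. Replacing the $\Lambda_{l_j}$ by the eigenvalues costs $O(n^{-1/3}\log n)$.
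\end{proof}

In the rest of this section $G$ is the resolvent of $W$, unless stated otherwise. Put
\[
E_0=\omega_1+n^{-2/3},\qquad g_i=-G_{ii}(E_0)>0 .
\]

\begin{lemma}\label{edge}
Fix $k$. Whp $W$ is regular and has the following properties.
\begin{enumerate}
\item[(i)] $\omega_j-\omega_{j+1}\ge n^{-2/3-\eps/2}$ for $j\le k$, and $\omega_1-\omega_{k+1}\le n^{-2/3+\eps/2}$.
\item[(ii)] Suppose that $z\in\mathbb C$, $\kappa>0$ and $B\ge1$ satisfy $|z-E_0|\le\kappa$ and $\min_l|\omega_l-z|\ge\kappa/B$. Then
\[
\max_i|G_{ii}(z)+g_i|\le Bn^{3\eps}\sqrt\kappa,\qquad \sum_l|\omega_l-z|^{-2}\le B^2n^{4/3+3\eps}.
\]
\item[(iii)] $\max_i|g_i-1|\le n^{-\eps/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regularity follows from Theorem \ref{ll}. Proposition \ref{comp} and Theorem \ref{ref}(ii) give (i).

By Proposition \ref{comp} and Theorem \ref{ref}(i), for each $l\ge n^\eps/2$ the inequality $E_0-\omega_l\ge c_1(l/n)^{2/3}$ fails with probability $O(n^{-\eps})$. Take a union bound over the powers of two, and use $E_0-\omega_l\ge n^{-2/3}$ for $l\le n^\eps$. We find that whp
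\[
x_l:=E_0-\omega_l\ge n^{-\eps}(l/n)^{2/3}\qquad\text{for all }l .
\]
For $z$ as in (ii), $|\omega_l-z|\ge\max(\kappa/B,\,x_l-\kappa)\ge(\kappa+x_l)/(3B)$. This gives the second bound in (ii). Together with \eqref{deloc} it also gives
\[
|G_{ii}(z)+g_i|\le n^{\nu-1}\sum_l\frac{3B\kappa}{x_l(\kappa+x_l)}\le3Bn^{\nu+2\eps}\int_0^\infty\frac{\kappa\,ds}{s^{2/3}(\kappa+s^{2/3})}\le Bn^{3\eps}\sqrt\kappa .
\]

For (iii), apply (ii) at $z=E_0+\ii n^{-1/2}$. Theorem \ref{ll} gives $|z-2|\le n^{-2\eps+o(1)}$, and hence $|G_{ii}(z)+1|\le n^{-\eps+o(1)}$.
\end{proof}

The next lemma improves (iii) on average. It is used only to show that $J=K$ when $0<\gamma<\mu/2$.

\begin{lemma}\label{avg}
Let $\psi=\max(n^{-1/3},n^{-\mu/2})$. Whp, $n^{-1}\sum_i|g_i-1|^2\le n^{C\eps}\psi^2$.
\end{lemma}

\begin{proof}
Put $\kappa=n^\eps\psi^2$ and $z=2+\ii\kappa$. Theorem \ref{ll} for $\tilde\Xi$ and Proposition \ref{comp} give $|E_0-2|\le\kappa$ whp. By Lemma \ref{edge}(ii), it suffices to prove the bound with $|G_{ii}(z)+1|$ in place of $|g_i-1|$.

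We first show that whp
\begin{equation}\label{m}
|m(z)+1|\le n^\eps\psi .
\end{equation}
Let $F:\mathbb C\to[0,1]$ be smooth, equal to $1$ on the disc of radius $1/2$, and supported in the unit disc. Put $\Phi=F((m(z)+1)/(n^\eps\psi))$. For a regular matrix, \eqref{deloc} gives $|(G^2)_{ij}|\le n^\nu\im m/\kappa$, and therefore
\[
|\partial^sm|=s!\,n^{-1}|\Tr(G\Delta)^sG|\le Cn^{s\nu}\,\frac{\im m}{n\kappa}.
\]
On the support of $\Phi$ we have $\im m\le n^\eps\psi$. Also $n\kappa\ge n^{1/3}$. So Lemma \ref{swap} applies to $\Phi$. Theorem \ref{ll} gives $\Phi(\tilde\Xi)=1$ whp, and \eqref{m} follows.

Let $G^{(i)}$ be the resolvent of $W$ with row and column $i$ removed, and $m^{(i)}=n^{-1}\Tr G^{(i)}$. Schur's formula reads
\[
1+\frac1{G_{ii}}=W_{ii}+(2-z)-(1+m^{(i)})-Z_i,\qquad Z_i=\sum_{j,l\ne i}\Big(W_{ij}W_{il}-\frac{\delta_{jl}}n\Big)G^{(i)}_{jl}.
\]
We have $|m^{(i)}-m|\le(n\kappa)^{-1}\le\psi$ and $G^{(i)}_{jj}=G_{jj}-G_{ij}^2/G_{ii}$. By \eqref{m} and Theorem \ref{ll}, whp all the events
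\[
\Omega_i=\Big\{\max_j|G^{(i)}_{jj}|\le2,\ |m^{(i)}+1|\le2n^\eps\psi\Big\}
\]
occur, and $\max_i|G_{ii}|\le2$. The event $\Omega_i$ does not depend on row $i$. Averaging over that row and using $\sum_{j,l}|G^{(i)}_{jl}|^2=n\im m^{(i)}/\kappa$, we get
\[
\E[|Z_i|^2;\Omega_i]\le4n\,\E w^4+\frac{4n^\eps\psi}{n\kappa}\le C\psi^2 .
\]
Here we used $n\psi^3\ge1$ and the bound $n\,\E w^4\le C(n^{-\mu}+\rho/n)$ from Lemma \ref{mom}. By Markov's inequality, whp $n^{-1}\sum_i(|Z_i|^2+W_{ii}^2)\le n^\eps\psi^2$. The lemma follows because $G_{ii}+1=G_{ii}(1+1/G_{ii})$.
\end{proof}

\subsection{Proof for eigenvalue statistics}
Write $G_S=U^TGU$, and let $n_+$ count positive eigenvalues. For real $E$ outside the spectrum of $W$, the two Schur complements of
\[
\begin{pmatrix}W-E&U\\U^T&-V^{-1}\end{pmatrix}
\]
are $H-E$ and $-V^{-1}-G_S(E)$. Since $n_+(-V^{-1})=r$, additivity of inertia gives
\begin{equation}\label{inertia}
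N_H(E)=N_W(E)+n_+\big(-V^{-1}-G_S(E)\big)-r .
\end{equation}
We also use the Woodbury identity
\begin{equation}\label{wood}
(H-z)^{-1}=G-GU(V^{-1}+G_S)^{-1}U^TG .
\end{equation}

Each marked site has its own threshold $\tau_k$. We define it, together with the index $J$, by
\[
\tau_k=(g_{i_k}g_{j_k})^{-1/2},\qquad J=\#\{k\le r:|y_k|>\tau_k\},\qquad d_k=\min\big(1,\big||y_k|-\tau_k\big|\big).
\]
By Lemma \ref{edge}(iii), whp $|\tau_k-1|\le2n^{-\eps/2}$ for all $k$. Let $D=\operatorname{diag}(d_1,d_1,\dots,d_r,d_r)$.

\begin{proposition}\label{key}
Let $0<\kappa\le2n^{-2\gamma-\delta}$ and $1\le B\le n^{2\eps}$. Let $E$ be a real function of $W$ such that whp $|E-E_0|\le\kappa$ and $\min_l|\omega_l-E|\ge\kappa/B$. Then whp
\[
N_H(E)=N_W(E)+J,\qquad \big\|D^{1/2}(V^{-1}+G_S(E))^{-1}D^{1/2}\big\|\le C,\qquad \Tr D^{-1}\le\rho n^{C\eps}.
\]
\end{proposition}

\begin{proof}
Condition on $r$, and on a matrix $W$ for which Lemma \ref{edge} and the assumptions on $E$ hold. Put $s_0=n^{-\eps}/\rho$ and $d_k^*=\max(d_k,s_0)$. Given $S$, the $d_k^*$ are independent. We claim that
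\begin{equation}\label{anti}
\min_kd_k\ge s_0\ \text{ whp},\qquad \E[1/d_k^*\mid S]\le n^{C\eps}.
\end{equation}
If $\gamma=0$, the first statement follows from \eqref{near1}, and the second holds because $1/s_0=n^{(\alpha+1)\eps}$. If $\gamma>0$, the density assumption and \eqref{tail} show that $|y_k|$ has a bounded density on $[1/4,4]$. Hence $\P(d_k\le s\mid S)\le Cs$, which gives both statements. The bound on $\Tr D^{-1}$ follows from \eqref{anti} and Markov's inequality.

Decompose $-V^{-1}-G_S(E)=T-R_1-R_2$. Here
\[
T=\bigoplus_{k\le r}\begin{pmatrix}g_{i_k}&-1/y_k\\-1/y_k&g_{j_k}\end{pmatrix},\qquad R_1=V^{-1}-V_0^{-1}+\operatorname{diag}(G_{ii}(E)+g_i)_{i\in S},
\]
and $R_2$ is the off-diagonal part of $G_S(E)$. The $k$-th block of $T$ has positive trace and determinant $\tau_k^{-2}-y_k^{-2}$. Therefore $n_+(T)=r+J$. The norm of this block is at most $2+|y_k|^{-1}$. Its least singular value is thus at least a constant times $|\tau_k^{-1}-|y_k|^{-1}|$, and so $|T|\ge c_2D$ for some constant $c_2>0$.

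By \eqref{approx}, Lemma \ref{edge}(ii) and \eqref{anti}, whp
\[
\|D^{-1/2}R_1D^{-1/2}\|\le s_0^{-1}\big(2n^{2\eps-1/3}+2n^{5\eps-\gamma-\delta/2}\big)\longrightarrow0 .
\]
For $R_2$ we estimate the Hilbert--Schmidt norm, with $D$ replaced by the matrix $D_*$ built from the $d_k^*$. First average over the $y_k$. By \eqref{anti},
\[
\E[1/(d_k^*d_l^*)\mid S]\le n^{C\eps}\quad(k\ne l),\qquad \E[(d_k^*)^{-2}\mid S]\le\rho n^{C\eps}.
\]
There are $O(\rho^2)$ entries of the first kind and $O(\rho)$ of the second. Next average over $S$. Two distinct positions in $S$ carry a uniform pair of distinct indices, so each entry of $R_2$ has mean square at most $\Tr G(E)^2/(n(n-1))$. Lemma \ref{edge}(ii) now gives
\[
\E\|D_*^{-1/2}R_2D_*^{-1/2}\|_{\mathrm{HS}}^2\le\rho^2n^{C\eps}\,\frac{\Tr G(E)^2}{n^2}\le\rho^2n^{C\eps-2/3}\longrightarrow0 .
\]
Since $D_*=D$ whp, the matrix $R=|T|^{-1/2}(R_1+R_2)|T|^{-1/2}$ has norm at most $1/2$ whp. Finally,
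\[
-V^{-1}-G_S(E)=|T|^{1/2}(\operatorname{sgn}T-R)|T|^{1/2}.
\]
This matrix has the same inertia as $T$, so \eqref{inertia} gives the first claim. The second claim follows from $|T|\ge c_2D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, claims (2) and (3)]
Put $\ell=n^{-2/3-\eps}$. By Lemma \ref{edge}(i), Proposition \ref{key} applies to $E=\omega_j\pm\ell$ for $j\le k$, with $\kappa=n^{-2/3+\eps}$ and $B=n^{2\eps}$. It gives $N_H(\omega_j+\ell)=J+j-1$ and $N_H(\omega_j-\ell)=J+j$. Since $\|\Xi-H\|\le\ell$, whp
\begin{equation}\label{stick}
|\lambda_{J+j}-\omega_j|\le2\ell\qquad(1\le j\le k).
\end{equation}
The matrix $W$ is independent of $\mathcal F_n$. Claim (3) therefore follows from \eqref{stick} and Proposition \ref{comp}, after mollifying $F$. Theorem \ref{ref}(ii) then gives (a), (b) and (c).

Next take $\kappa=2n^{-2\gamma-\delta}$, $B=1$ and $E=E_0+\kappa$. Then whp $N_H(E)=J$, so $\lambda_J\ge\omega_1+\kappa-\ell$. With \eqref{stick} this proves claim (2).
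\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, claim (1)]
Only the sites with $||y_k|-1|\le2n^{-\eps/2}$ can be counted differently by $J$ and $K$. So \eqref{near1} gives $(J-K)/n^\gamma\to0$, and $J=K$ whp if $\gamma=0$.

Suppose $0<\gamma<\mu/2$. Given $W$ and $S$, the probability that $|y_k|$ lies between $1$ and $\tau_k$ is at most $C(|g_{i_k}-1|+|g_{j_k}-1|)$. Average over $S$ and use Lemma \ref{avg}. This gives $\P(J\ne K)\le\rho n^{C\eps}\psi+o(1)\to0$.

It remains to locate the outliers. Fix $z$ with $0<\im z\le3$, or a real $z>2$. Then
\begin{equation}\label{macro}
\|G_S(z)-\msc(z)\|\to0\quad\text{in probability}.
\end{equation}
For the diagonal this follows from Theorem \ref{ll}; for real $z$, use also that $G$ is whp Lipschitz near $z$. For the off-diagonal part, the squared Hilbert--Schmidt norm has mean $O(\rho^2/n)$ over $S$.

Take $z=f(\theta)$ with $\theta>1$. Then $-V^{-1}-G_S(z)$ is within $o(1)$ of $\theta^{-1}-V_0^{-1}$, whose eigenvalues are $\theta^{-1}\pm|y_k|^{-1}$. By \eqref{inertia}, for fixed $1<\theta'<\theta<\theta''$, whp
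\[
\#\{k:\zeta_k>\theta''\}\le N_H(f(\theta))\le\#\{k:\zeta_k>\theta'\}.
\]
Moreover, interlacing and the semicircle law give $\lambda_k\ge2-o(1)$ for $k\le\sqrt n$. Let $\theta$ run over a fine finite grid. We obtain $\lambda_k-f(\zeta_k)\to0$ uniformly over those $k\le\sqrt n$ with $\zeta_k\le A$, for any fixed $A$. If $\zeta_k>A\ge1$, Weyl's inequality gives $|\lambda_k-\zeta_k|\le4$, so $|\lambda_k/f(\zeta_k)-1|\le5/A$. Letting $A\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}, claim (1)]
Here $J=K$ whp, and $K$ is $\mathcal F_n$-measurable and asymptotically Poisson. On $\{K=l\}$ with $l<k$, Theorem \ref{main}(3) shows that $n^{2/3}(\lambda_k-L_n)$ converges in conditional law to $\chi_{k-l}$. On $\{K\ge k\}$ it tends to $+\infty$, by Theorem \ref{main}(2) and (3).
\end{proof}

\subsection{Eigenvector statistics}

\begin{proof}[Proof of Theorem \ref{main}, claim (4)]
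Let $E=\omega_j+\ell$ and $\mathbf w=(\omega_j-E)(H-E)^{-1}u_j$. By \eqref{wood},
\[
\mathbf w=u_j-G(E)U(V^{-1}+G_S(E))^{-1}U^Tu_j .
\]
The bound \eqref{deloc} gives
\[
\|D^{-1/2}U^Tu_j\|^2\le n^{\nu-1}\Tr D^{-1},\qquad \|G(E)UD^{-1/2}\|_{\mathrm{HS}}^2\le n^{\nu-1}\Tr G(E)^2\,\Tr D^{-1}.
\]
By Proposition \ref{key} and Lemma \ref{edge}(ii), whp $\|\mathbf w-u_j\|\le\rho n^{C\eps-1/3}\to0$.

By construction $\|(H-E)\mathbf w\|=\ell$, so $\|(\Xi-E)\mathbf w\|\le3\ell$. By \eqref{stick}, Lemma \ref{edge}(i) and claim (2), every eigenvalue of $\Xi$ other than $\lambda_{J+j}$ is whp at distance at least $n^{\eps/2}\ell/2$ from $E$. So the component of $\mathbf w$ orthogonal to $v_{J+j}$ has norm at most $6n^{-\eps/2}$. Take $u=\pm u_j$ and use \eqref{deloc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}, claim (2)]
Since $K$ is tight, we may fix $k$. For fixed nonreal $z$ we have $U^T(H-z)^{-1}U=(G_S^{-1}+V)^{-1}$. Also $U^T\mathbf x_k$ is an eigenvector of $V_0$ with eigenvalue $\zeta_k$. By \eqref{approx} and \eqref{macro},
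\[
\langle\mathbf x_k,(\Xi-z)^{-1}\mathbf x_k\rangle-\big(\zeta_k+\msc(z)^{-1}\big)^{-1}\to0
\]
in probability, for $0<\im z\le3$. For $\theta>1$, the function $(\theta+\msc^{-1})^{-1}=(\theta-z-\msc)^{-1}$ is the Stieltjes transform of a probability measure. Its only mass in $(2,\infty)$ is an atom at $f(\theta)$, of weight $1-\msc(f(\theta))^2=1-\theta^{-2}$.

The vector $(\zeta_1,\dots,\zeta_{k+1})$ converges in law, and the limiting coordinates are a.s.\ distinct and different from $1$. By Skorokhod's theorem we may assume that these limits, and the limit in Theorem \ref{main}(1), hold almost surely. If $\zeta_k\to\theta>1$, then $\lambda_k$ is eventually the only eigenvalue in a small fixed neighborhood of $f(\theta)$. Weak convergence of the spectral measure of $\mathbf x_k$ gives $\langle v_k,\mathbf x_k\rangle^2\to1-\theta^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}, claim (3)]
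Now $\rho=n^{\alpha\eps}$. Apply Theorem \ref{main}(1) to $\Xi$ and to $-\Xi$. This gives $\beta_n\to0$, with $\beta_n\ge1/\log n$, such that whp $|\lambda_k|\le2+\beta_n$ for all $K<k\le n-K$. Put $\eta=\rho^3n^{3\eps-1}$. Let $\mathcal Z$ be the set of points $E+\ii\eta$ with $E\in\eta\mathbb Z$ and $|E|\le2+\beta_n$.

Condition on a matrix $W$ for which Theorem \ref{ll} holds. For $z\in\mathcal Z$ and $i\le n$, let
\[
\mathcal B=\{j:|G_{ij}(z)|>n^{-\eps}/\rho\}.
\]
Since $\sum_j|G_{ij}|^2=\im G_{ii}/\eta\le2/\eta$, we have $|\mathcal B|\le2n^{1-\eps}/\rho$. The probability that $S$ contains $l$ elements of $\mathcal B$ is at most $(2r|\mathcal B|/n)^l\le(Cn^{-\eps})^l$. Take $l=\lceil3/\eps\rceil$ and a union bound over the $O(n^2)$ pairs $(z,i)$. Bound the exceptional entries by Theorem \ref{ll}. We find that whp, for all $z\in\mathcal Z$ and all $i\le n$,
\begin{equation}\label{rows}
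\sum_{j\in S}|G_{ij}(z)-\delta_{ij}\msc(z)|\le n^{-\eps/2}.
\end{equation}
In particular $\|G_S-\msc\|\le n^{-\eps/2}$ on $\mathcal Z$.

On $\mathcal Z$ we have $1-C\sqrt{\beta_n}\le|\msc|\le1$. By \eqref{near1} and \eqref{approx}, whp $||\theta_k|^{-1}-1|\ge\beta_n^{1/4}$ for all $k$. The normal matrix $V^{-1}+\msc$ has eigenvalues $\msc\pm1/\theta_k$, all of modulus at least $\beta_n^{1/4}/2$. Hence $\|(V^{-1}+G_S)^{-1}\|\le\log n$. By \eqref{wood} and \eqref{rows}, $|((H-z)^{-1})_{ii}|\le C\log n$ for all $z\in\mathcal Z$ and all $i$.

Let $K<k\le n-K$, and choose $z\in\mathcal Z$ with $|\operatorname{Re}z-\lambda_k|\le\eta$. By \eqref{approx}, $\|(H-z)v_k\|\le3\eta$. Therefore
\[
|v_k(i)|\le3\eta\,\|(H-\bar z)^{-1}\mathbf e_i\|=3\big(\eta\im((H-z)^{-1})_{ii}\big)^{1/2}\le n^{-1/2+C\eps}.\qedhere
\]
\end{proof}

\section{Proof for the exponent $10/3$}\label{s3}

The idea is to move one entry across the value $1$. This changes $K$ by one, but it cannot carry an eigenvalue far from the edge.

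\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that both statements hold. Fix $s\in(0,1)$; the constants below do not depend on $s$. Put
\[
I_-=(1-sn^{-1/3},1],\qquad I_+=(1,1+sn^{-1/3}].
\]
Let $\Xi(x)$ be $\Xi$ with the entries $(1,2)$ and $(2,1)$ set to $x$. Let $x_\pm$ be independent of $\Xi$ and distributed as an entry conditioned to lie in $I_\pm$. Put $\Xi^\pm=\Xi(x_\pm)$.

The number $N_\pm$ of sites $i<j$ with $\Xi_{ij}\in I_\pm$ is binomial. For large $n$ its mean is at least $c_3sn^{\gamma-1/3}\ge c_3s$, with $c_3>0$. Let $\mathcal A$ be a set of matrices that is invariant under relabeling of the indices. By exchangeability and the Cauchy--Schwarz inequality,
\begin{equation}\label{contig}
\P(\Xi^\pm\in\mathcal A)=\frac{\E[N_\pm;\Xi\in\mathcal A]}{\E N_\pm}\le C\sqrt{\P(\Xi\in\mathcal A)/s}.
\end{equation}

Let $Y$ be the minor on $\{3,\dots,n\}$, and let $K'$ be the count $K$ computed for $Y$. Whp $K'=o(n)$, and no entry in the first two rows of $\Xi$ exceeds $1$ in modulus. Then $K(\Xi^-)=K'$ and $K(\Xi^+)=K'+1$. Define
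\[
\varphi(x)=\lambda_{K'+1}(\Xi(x))-\lambda_{K'+2}(Y)\ge0 .
\]
Cauchy interlacing gives
\begin{equation}\label{inter}
\varphi(x_+)\ge\lambda_{K'+1}(\Xi^+)-\lambda_{K'+2}(\Xi^+),\qquad \varphi(x_-)\le\lambda_{K'+1}(\Xi^-)-\lambda_{K'+4}(\Xi^-).
\end{equation}
By the first assumed statement and \eqref{contig}, $n^{2/3}\varphi(x_+)\to\infty$ in probability.

Let $Z$ be the $(n-2)\times2$ off-diagonal block of $\Xi$. Let $u,u'$ be orthonormal eigenvectors of $Y$ with indices $K'+1$ and $K'+2$, and let $Q$ be the $2\times2$ matrix with rows $u^TZ$ and $u'^TZ$. The block $Z$ is independent of $Y$.

By \cite[Theorem 1.1]{RV}, a $d$-dimensional orthogonal projection of a vector with independent coordinates, each with density at most $\|\varrho\|_\infty$, has density at most $(C\|\varrho\|_\infty)^d$. So, given $Y$, the matrix $\sqrt n\,Q$ has a bounded density on $\R^4$. It also has bounded second moments. Hence there is $C_1$ such that $\|Q^{-1}\|^2\le C_1n$ with probability at least $3/4$.

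Let $(v',v'')\in\R^2\times\R^{n-2}$ be a unit eigenvector of $\Xi(x)$ for $\lambda=\lambda_{K'+1}(\Xi(x))$. Then $Zv'=(\lambda-Y)v''$. The eigenvalues of $u$ and $u'$ both lie in $[\lambda-\varphi(x),\lambda]$, so $\|Qv'\|\le\varphi(x)$. The function $\varphi$ is Lipschitz. By first-order perturbation theory, for almost every $x$,
\[
|\varphi'(x)|\le\|v'\|^2\le\|Q^{-1}\|^2\varphi(x)^2 .
\]
Integrate this from $x_+$ to $x_-$. For large $n$, with probability at least $2/3$,
\[
\frac1{\varphi(x_-)}\le\frac1{\varphi(x_+)}+2C_1sn^{2/3}\le3C_1sn^{2/3}.
\]
Now use \eqref{inter}, \eqref{contig} and the second assumed statement. We obtain
\[
\frac12\le C\Big(s^{-1}\,\P\big(\chi_1-\chi_4\ge(3C_1s)^{-1}\big)\Big)^{1/2}
\]
for every $s\in(0,1)$. The right side tends to $0$ as $s\to0$, because $\chi_1-\chi_4$ is integrable. This is a contradiction.
\end{proof}

\end{document}
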